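\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\s}{\sigma}
\newcommand{\cU}{\mathcal{U}}

\title{On the rate of convergence to the ultrametric solution of the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the unperturbed Sherrington--Kirkpatrick model in zero field, at any positive temperature below the critical one. We prove a variational principle for three real replicas: their exact pressure at fixed overlaps is asymptotically maximal on the ultrametric triples, and elsewhere it is smaller by at least a power of the distance from these triples. A violation of ultrametricity of size $\delta$ therefore has probability at most $C\exp(-N\delta^K/C)$. We deduce that the joint law of the overlaps of any fixed number of replicas is within $O(N^{-\kappa})$ of the replica prediction. The exponents do not depend on the temperature. The main tool is a quantitative form of separability.
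\end{abstract}

\section{Introduction}

Parisi \cite{P98} proposed that ultrametricity is selected by a variational principle. He used the free energy truncated near the critical temperature, and he checked the principle when the overlap takes two or three values. He also discussed separability, the property that the overlap determines the other observables of a pair of replicas, and he left open whether it can be derived outside the algebraic framework. Parisi and Ricci-Tersenghi \cite{PRT} later argued that separability and replica equivalence should force ultrametricity.

The infinite volume picture has since been established. Panchenko \cite{PanU} proved that the Ghirlanda--Guerra identities \cite{GG} imply ultrametricity, which covers generic and suitably perturbed models. Jagannath \cite{Jag} described large finite systems that satisfy these identities approximately. The result closest to ours is due to Aronow and Lopatto \cite{AL2}: the overlap array of the unperturbed Sherrington--Kirkpatrick (SK) model converges to the Ruelle cascade of the Parisi measure. Their argument identifies subsequential limits and gives no rate. Polynomial rates are known for the free energy \cite{AL1}. A replica computation \cite{FPV} predicts that violating ultrametricity costs a free energy which grows as a power of the violation.

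Here we prove a power law lower bound on this cost, and a polynomial rate of convergence for the whole overlap array, throughout the low temperature phase. Section 2 contains the definitions and the statements. In sections 3 and 4 we prepare the properties of the Parisi measure and the replica algebra that we need. In section 5 we prove separability. In section 6 we derive the variational principle from it, and in section 7 we obtain the rate of convergence.

\section{Real replicas}

\subsection{The model and the results}

Fix $\beta>1$. Let $A$ be a symmetric $N\times N$ matrix with independent centered Gaussian entries, of variance $1/N$ off the diagonal and $2/N$ on it. For $\s\in\{\pm1\}^N$ put
\[
H(\s)=\frac\beta2\,\s\cdot A\s,\qquad Z=\sum_\s e^{H(\s)},\qquad G(\s)=\frac{e^{H(\s)}}{Z},\qquad F_N=\frac1N\E\log Z .
\]
The diagonal of $A$ does not affect $G$. We write $\PP$ for the joint law of $A$ and of independent samples $\s^1,\s^2,\dots$ from $G$. The overlaps are $R(\s,\tau)=\s\cdot\tau/N$ and $R_{ab}=R(\s^a,\s^b)$.

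Let $F=\lim F_N$ and let $\mu$ be the Parisi measure. Put $x(q)=\mu([0,q])$ and $q_*=\max\supp\mu$. The Ruelle cascade with overlap law $\zeta$ gives the exchangeable ultrametric array that satisfies the Ghirlanda--Guerra identities and has one-overlap law $\zeta$ \cite{PanB}.

Throughout, $C$ denotes a constant depending on $\beta$, and $C_n$ may also depend on $n$. The exponents $K$ and $\kappa$ are positive numerical constants. All of them may change from line to line.

Let $\cU$ be the set of triples in $[-q_*,q_*]^3$ whose two smallest moduli are equal and whose product is nonnegative. These are the ultrametric triples, up to the reversal of each replica. For a symmetric $3\times3$ matrix $Q$, let $\Delta(Q)$ be the distance of $(Q_{12},Q_{13},Q_{23})$ from $\cU$ in the maximum norm. If $Q$ is the overlap matrix of some triple of configurations of size $N$, define
\[
Z_N(Q)=\sum_{(R_{ab})_{a,b\le3}=Q}e^{H(\s^1)+H(\s^2)+H(\s^3)},\qquad F_N(Q)=\frac1N\E\log Z_N(Q).
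\]

\begin{theorem}[variational principle]\label{T1}
For every $N$ and every such $Q$,
\begin{equation}\label{gap}
F_N(Q)\le 3F-\Delta(Q)^K/C .
\end{equation}
Conversely, if $\Delta(Q_N)\to0$ then $F_N(Q_N)\to3F$.
\end{theorem}

\begin{theorem}[ultrametricity]\label{T2}
For every $N$ and every $\delta\in(0,1]$,
\[
\PP\big(\Delta((R_{ab})_{a,b\le3})>\delta\big)\le C\exp(-N\delta^K/C).
\]
\end{theorem}

\begin{theorem}[rate of convergence]\label{T3}
Let $(q_{ab})$ be the array of the Ruelle cascade with overlap law $\mu$, and let $(s_a)$ be independent fair signs. For every $n\ge2$ and every $N$ there is a coupling such that
\[
\E\max_{a<b\le n}|R_{ab}-s_as_bq_{ab}|\le C_nN^{-\kappa}.
\]
In particular, the law of $|R_{12}|$ is within Wasserstein distance $CN^{-\kappa}$ of $\mu$.
\end{theorem}

\subsection{Negligible quantities}

We call a function $\xi=\xi_N$ of $A$ and of finitely many replicas \emph{negligible} if
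\[
\PP(|\xi|>\delta)\le C\exp(-N\delta^K/C)\qquad(N\ge1,\ 0<\delta\le1).
\]
Since $K$ and $C$ may be increased, it is enough to prove this for $\delta\ge CN^{-\kappa}$, and a prefactor polynomial in $N$ is harmless. Sums and fixed positive powers of negligible quantities are negligible, and so is the number $CN^{-\kappa}$.

A negligible quantity stays small under a change of measure. Suppose that $\PP'(B)\le e^{\eta N}\PP(B)+r$ for all events $B$ depending on the arguments of $\xi$, with $\eta$ small. Then
\begin{equation}\label{transfer}
\PP'(|\xi|>C\eta^{1/K})\le Ce^{-\eta N}+r .
\end{equation}

We shall use two standard facts. The norm $\|A\|$ has bounded moments, and $\PP(\|A\|>3)\le Ce^{-N/C}$. Moreover, for a fixed set $B$ of $n$-tuples of configurations, $n\le3$, and $0<a\le1$, Gaussian concentration gives
\begin{equation}\label{GC}
\E\log G^{\otimes n}(B)\le-aN\quad\Longrightarrow\quad\PP(B)\le2e^{-Na^2/C}.
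\end{equation}

\section{The Parisi measure}

\subsection{Known results}

From Aronow and Lopatto \cite[Theorem 1.1 and section 1.2, step 4]{AL1} we take
\begin{equation}\label{rate}
0\le F-F_N\le CN^{-1/2},\qquad x(q)\ge q/C\ \text{ for small }q .
\end{equation}

For a probability measure $\pi$ on $[0,1]$ with distribution function $x_\pi$, consider the Parisi equation and its diffusion:
\begin{gather*}
\partial_su+\tfrac12\beta^2(u_{yy}+x_\pi u_y^2)=0,\qquad u(1,y)=\log\cosh y,\\
dy_s=\beta^2x_\pi(s)u_y(s,y_s)\,ds+\beta\,dB_s,\qquad y_0=0 .
\end{gather*}
Put $u_j=\partial_y^ju$. Inside expectations these functions are evaluated at $(s,y_s)$. They are bounded uniformly in $\pi$, and $0<u_2\le1$. Define
\[
\Theta(s)=\E u_1^2,\qquad W(s,m)=\E[u_3^2-2mu_2^3].
\]
We use the following results from Lopatto \cite{Lop} (Theorem 1.1, section 2, and the results summarized in section 1.1, steps 1--4).

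\begin{itemize}
\item[(a)] The support of $\mu$ is $[0,q_*]$, with $0<q_*<1$. There is an atom at $q_*$, and the rest of $\mu$ has a density $x'$ which is smooth on the closed interval. For $\pi=\mu$ and $s<q_*$ we have $\Theta(s)=s$ and $W(s,x(s))=0$.

\item[(b)] The expectation of a polynomial in the $u_j$ is continuous in $(\pi,s)$. It is absolutely continuous in $s$, with derivative $\E p_0+x_\pi(s)\E p_1$, where the polynomials $p_0,p_1$ do not depend on $\pi$. In particular $\Theta'=\beta^2\E u_2^2$ and $\Theta''=\beta^4W(s,x_\pi(s))$.

\item[(c)] Suppose that $x_\pi\equiv m>0$ on an open interval. There $\Theta'$ is first decreasing and then increasing, and either part may be empty. Write the density of $y_s$ as $e^{mu-V}$ and put
\begin{gather*}
z=-\frac{u_3}{2u_2},\qquad D=z_y-mu_2,\qquad\Phi=2z^2-mu_2,\\
\Psi=(V_y+z-mu_1)^2+z^2+mu_2-V_{yy}.
\end{gather*}
The functions $V,\Phi,\Psi$ are even in $y$. For $y\ge0$,
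\begin{equation}\label{shape}
D\ge0,\qquad z\ge mu_1,\qquad V_{yy}\ge\frac1{\beta^2s},\qquad V_{yyy}\le0 .
\end{equation}
Let a tilde denote averages over $y_s$ reweighted by $u_2^2$, and let $f=\widetilde\E\Phi=W(s,m)/(2\E u_2^2)$. Then
\begin{equation}\label{cov}
\beta^{-2}f'-f\,\widetilde\E D\ \ge\ \tfrac12\widetilde{\operatorname{Cov}}(\Phi,\Psi).
\end{equation}
This is the covariance identity of \cite{Lop} with one nonnegative term dropped. Our $D$ and $\Psi$ are called $Q$ and $K$ there.
\end{itemize}
Facts (b) and (c) do not require $\pi$ to be the minimizer.

\subsection{Two consequences}

\begin{lemma}\label{L1}
We have $x'\ge1/C$ on $[0,q_*)$. For $\pi=\mu$ we also have $q-\Theta(q)\ge(q-q_*)^2/C$ on $[q_*,1]$.
\end{lemma}

\begin{proof}
In the situation of (c), for $y\ge0$, the inequalities (\ref{shape}) and $u_1u_2\le y$ give
\begin{align*}
\Phi_y&=4zD+6mzu_2\ \ge\ 3m^2(u_1^2)_y,\\
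\Psi_y&=2(V_y+z-mu_1)(V_{yy}+D)+2zD-V_{yyy}\ \ge\ 2y\beta^{-4}\ \ge\ \beta^{-4}(u_1^2)_y .
\end{align*}
Increasing functions of $|y|$ are nonnegatively correlated. The right side of (\ref{cov}) is therefore at least $\frac32m^2\beta^{-4}\widetilde{\operatorname{Var}}(u_1^2)$.

Let $W_1(s,m)$ be the expression given by (b) for $\partial_sW(s,m)$, with $x_\pi(s)$ replaced by $m$. Fix $s\in(0,q_*]$ and $m=x(s-)>0$. Approximate $\mu$ by measures whose distribution function equals $m$ near $s$, and pass to the limit in (\ref{cov}) using (b). Since $W(s,m)=0$ for $\mu$, we obtain
\[
\frac{W_1(s,m)}{2\beta^2\E u_2^2}\ \ge\ \tfrac32m^2\beta^{-4}\,\widetilde{\operatorname{Var}}(u_1^2)>0 .
\]
The variance is positive because $y_s$ has a density and $u_1$ is strictly increasing. Differentiating $W(s,x(s))=0$ gives $2x'(s)\E u_2^3=W_1(s,x(s-))$, also at $q_*$ by continuity. Thus $x'>0$ on $(0,q_*]$. By (\ref{rate}), $x'(0)>0$. Continuity proves the first claim.

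The function $\Theta(q)-q$ and its derivative vanish at $q_*$, and
\[
\Theta''(q_*+)=-2\beta^4\mu(\{q_*\})\,\E u_2^3<0 .
\]
By (c), the derivative changes sign at most once on $(q_*,1)$. Since $\Theta(1)<1$, the function is negative on $(q_*,1]$, and the second claim follows.
\end{proof}

\begin{lemma}\label{L2}
$(|R_{12}|-q_*)_+$ is negligible.
\end{lemma}

\begin{proof}
We apply the two-replica Guerra--Talagrand bound \cite{Tal,Chen} in the usual way. For the constraint $R_{12}=q\ge0$, take the two fields equal up to time $q$ and with independent increments afterwards. Take the parameter $x/2$ before $q$ and $x$ after $q$. As a function of the Lagrange multiplier, the bound has value $2F$ and derivative $\Theta(q)-q$ at zero, and its second derivative is at most $1$. Hence
\[
\frac1N\E\log\sum_{R_{12}=q}e^{H(\s^1)+H(\s^2)}\le2F-\tfrac12(q-\Theta(q))^2 .
\]
Now use Lemma \ref{L1}, (\ref{rate}), (\ref{GC}) and the symmetry $q\to-q$, and sum over the $N+1$ values of $q$.
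\end{proof}

For $q\in[-1,1]$ and $k\ge1$ we define
\[
\lambda(q)=\int_{|q|}^1x(s)\,ds,\qquad\chi_k(q)=\int_0^qk\lambda(s)^{k-1}ds .
\]
Lemma \ref{L1} gives $x(s)\ge s/C$ on $[0,1]$, so that
\begin{equation}\label{modulus}
(|q|-|q'|)^2/C\le|\lambda(q)-\lambda(q')|\le|q-q'| .
\end{equation}

\section{The replica algebra}

\subsection{Products of hierarchical matrices}

We recall the multiplication of Parisi matrices and its diagonalization \cite{MP}, allowing matrix valued entries. Let $(t_{ll'})$ be the array of a Ruelle cascade with overlap law $\zeta$ on $[0,T]$, and let $m(t)=\zeta([0,t])$. Let $a,b$ be Lipschitz paths of square matrices with $a_0=b_0=0$. The three-overlap law of the cascade says that $2\E[a_{t_{13}}b_{t_{23}}\mid t_{12}=t]$ equals
\[
I_t=\int_{[0,t]}ab\,d\zeta+m(t)a_tb_t+a_t\int_{(t,T]}b\,d\zeta+\Big(\int_{(t,T]}a\,d\zeta\Big)b_t .
\]
The product of $a$ and $b$ is the path
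\begin{equation}\label{prod}
(a*b)_t=a_Tb_t+a_tb_T-I_t .
\end{equation}
The value at $T$ represents the diagonal of the Parisi matrix, and $(a*b)_T=a_Tb_T-\int ab\,d\zeta$. Rearranging (\ref{prod}) gives
\[
(a*b)_t=\Big(a_T-\int a\,d\zeta\Big)b_t+a_t\Big(b_T-\int b\,d\zeta\Big)-\int_{[0,t]}(a_t-a_s)(b_t-b_s)\,d\zeta(s).
\]
So $a*b$ is Lipschitz and vanishes at $0$. Its derivative is $\dot a\hat b+\hat a\dot b$, where $\hat a_t=\int_t^Tm(s)\dot a_s\,ds$. It follows that $\widehat{a*b}=\hat a\hat b$. By induction, the powers $\Gamma^{(1)}=\Gamma$, $\Gamma^{(k+1)}=\Gamma^{(k)}*\Gamma$ of a path $\Gamma$ satisfy
\begin{equation}\label{powers}
\dot\Gamma^{(k)}_t=\sum_{i=0}^{k-1}\Lambda_t^i\,\dot\Gamma_t\,\Lambda_t^{k-1-i},\qquad\Lambda_t=\int_t^Tm(s)\dot\Gamma_s\,ds .
\end{equation}
For $T=1$, $\Gamma_t=t$ and $\zeta=\mu$, these powers are the functions $\chi_k$, and $\chi_j*\chi_k=\chi_{j+k}$.

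\subsection{Observables that multiply in the same way}

Define the Chebyshev polynomials by $\sum_kU_k(y)z^k=(1-yz+z^2)^{-1}$, with $U_{-1}=0$. As is familiar from free probability, they are the Wick powers of a semicircular variable. Put
\[
Y_k(\s,\tau)=\frac{\s\cdot U_{k-1}(A)\tau}{\beta^{k-1}N},\qquad\text{so that }Y_1=R .
\]
Only $k\le16$ will be used.

\begin{lemma}\label{L3}
Fix $\s,\tau$, and let $v=\beta^{1-j}U_{j-1}(A)\s$ and $v'=\beta^{1-k}U_{k-1}(A)\tau$. Let $w(A)\ge0$ be smooth and bounded, with bounded gradient. Then
\[
\Big|\E\big[w\,Y_{j+k}(\s,\tau)\big]-\frac1{\beta N^2}\E\,dw(A)[vv'^T+v'v^T]\Big|\le\E[w\,\theta],
\]
where $\theta=\theta(A)$ does not depend on $w,\s,\tau$, and $\E\theta\le CN^{-1/2}$.
\end{lemma}

\begin{proof}
We have
\[
U_{j+k-1}=U_{j-1}\,y\,U_{k-1}-U_{j-2}U_{k-1}-U_{j-1}U_{k-2}.
\]
The first term contributes $v\cdot Av'/(\beta N)$ to $Y_{j+k}$. Integrate it by parts, using $\E[A_{il}\varphi]=N^{-1}\E\,d\varphi[E_{il}+E_{li}]$, where $E_{il}$ are the matrix units. The derivative of $w$ gives the stated term.

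For the derivatives of $v$ and $v'$, the generating function gives $dU_p(A)[B]=\sum_{i+i'=p-1}U_i(A)BU_{i'}(A)$. Thus $v$ contributes
\[
\beta^{1-j-k}\sum_{i+i'=j-2}\frac{\Tr U_i(A)}N\;\frac{\s\cdot U_{i'}(A)U_{k-1}(A)\tau}N ,
\]
together with terms bounded by $C(1+\|A\|)^{j+k}/N$. The term $i=0$ cancels the contribution of $-U_{j-2}U_{k-1}$. For $i\ge1$ the polynomial $U_i$ has mean zero under the semicircle law, and $N^{-1}\Tr U_i(A)$ is $O(N^{-1/2})$ in $L^2$. The derivative of $v'$ is treated in the same way.
\end{proof}

We shall take for $w$ the probability, given the disorder, that the replicas have prescribed values. We then multiply by a bounded function of these values and sum. The total error is $O(N^{-1/2})$. For any configuration $\rho$,
\[
dH(\rho)[vv'^T+v'v^T]=\beta N^2\,Y_j(\s,\rho)Y_k(\rho,\tau).
\]
So \emph{each Boltzmann factor $e^{H(\rho)}$ in $w$ contributes $Y_j(\s,\rho)Y_k(\rho,\tau)$, and each normalizing sum contributes minus the same expression for a new sample from the measure that it normalizes.}

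\section{Separability}

\begin{theorem}[separability]\label{T4}
For $k\le16$, the quantities $Y_k(\s^1,\s^2)-\chi_k(R_{12})$ and $Y_k(\s^1,\s^1)-\chi_k(1)$ are negligible.
\end{theorem}

We first show that $Y_k$ is close to some function of the overlap, and then identify this function.

\subsection{Conditioning on the replicas}

Given $\s^1,\dots,\s^n$, the density of $A$ is proportional to
\[
\exp\Big(-\frac N4\Tr A^2+\sum_{l\le n}H(\s^l)-n\log Z\Big).
\]
Since $\log Z$ is convex in $A$, this law is strongly log-concave. This observation is used in \cite{AL1} for one replica, and in \cite{EA} for one and two replicas. If $\varphi(A)$ is $L$-Lipschitz in the Frobenius norm, the Bakry--\'Emery criterion \cite{BGL} gives, under the conditional law,
\begin{equation}\label{BE}
\operatorname{Var}\varphi\le2L^2/N,\qquad\E e^{t(\varphi-\E\varphi)}\le e^{t^2L^2/N}.
\end{equation}

Modify $U_{k-1}$ so that it is continuous and constant on each side of $[-3,3]$. This changes $Y_k$ only when $\|A\|>3$. A Lipschitz function of a symmetric matrix is Lipschitz in the Frobenius norm, so the modified $Y_k(\s^1,\s^2)$ is bounded and $C$-Lipschitz.

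The model is invariant under permutations and sign changes of the sites. These act transitively on the pairs with a given overlap. Hence the conditional mean of the modified $Y_k(\s^1,\s^2)$, given $(\s^1,\s^2)$, is a function $g_k(R_{12})$, which depends on $N$. Reversing $\s^2$ shows that $g_k$ is odd. Similarly, the conditional mean of the modified $Y_k(\s^1,\s^1)$ given $\s^1$ is a constant $d_k$. By (\ref{BE}),
\begin{equation}\label{sep0}
Y_k(\s^1,\s^2)-g_k(R_{12})\quad\text{and}\quad Y_k(\s^1,\s^1)-d_k\quad\text{are negligible.}
\end{equation}

We can move the overlap from $q$ to $q'$ by flipping $N|q-q'|/2$ spins of $\s^2$. The observable changes by at most $C|q-q'|^{1/2}$. The exponent of the conditional density changes by a linear function of $A$ of norm at most $CN|q-q'|^{1/2}$. Interpolate linearly between the two exponents. The derivative of the mean is a covariance, and (\ref{BE}) holds along the interpolation. We get
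\begin{equation}\label{holder}
|g_k(q)-g_k(q')|\le C|q-q'|^{1/2}.
\end{equation}
We extend $g_k$ to $[-1,1]$ by linear interpolation, which preserves (\ref{holder}).

\subsection{The value of the conditional means}

Let $\tilde\mu$ be a finitely supported measure on $[0,q_*]$ within Wasserstein distance $1/N$ of $\mu$. Take a cascade with overlap law $\tilde\mu$, weights $v_\alpha$ and overlaps $q_{\alpha\alpha'}$. Take Gaussian vectors $y(\alpha)\in\mathbb R^N$ whose coordinates are independent, each with covariance $q_{\alpha\alpha'}$. Let $\PP_s$ be the law under which the replicas $(\s^l,\alpha^l)$ are drawn with weights proportional to
\[
v_\alpha\exp\big(\sqrt s\,H(\s)+\beta\sqrt{1-s}\;y(\alpha)\cdot\s\big).
\]
Under $\PP_s$, the array $q_{ll'}=q_{\alpha^l\alpha^{l'}}$ still has the law of the cascade \cite[Theorem 4.4]{PanB}. Guerra's sum rule \cite{Gue} states that the Parisi functional of $\tilde\mu$ exceeds $F_N$ by
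\[
\frac{\beta^2}4\int_0^1\E_s(R_{12}-q_{12})^2\,ds .
\]
The Parisi functional is Lipschitz in the Wasserstein distance, so by (\ref{rate}) this integral is at most $CN^{-1/2}$. Put $\eta=N^{-1/4}$. We can fix $s\in[1-\eta,1]$ such that
\begin{equation}\label{sync}
\E_s(R_{12}-q_{12})^2\le C\eta .
\end{equation}

On $\{\|A\|\le3\}$, the Gibbs measure $G_s$ of $\sqrt sH$ is at most $e^{C\eta N}G$. The extra weight $J(\s)=\sum_\alpha v_\alpha e^{\beta\sqrt{1-s}\,y(\alpha)\cdot\s}$ has $G_s$-average at least $1$, by spin reversal symmetry. It is independent of $A$, and $\E J(\s)J(\tau)\le e^{2\beta^2\eta N}$. Therefore, for events depending on $(A,\s^1,\s^2)$,
\begin{equation}\label{dom}
\PP_s(B)\le e^{C\eta N}\PP(B)+Ce^{-N/C}.
\end{equation}
By (\ref{transfer}) and (\ref{sep0})--(\ref{dom}), under $\PP_s$ we may replace $Y_k(\s^l,\s^{l'})$ by $g_k(q_{ll'})$ when $l\ne l'$, and by $d_k$ when $l=l'$. The error is $O(N^{-\kappa})$ in $L^2$.

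Apply Lemma \ref{L3} with indices $(k,1)$, first for two replicas and then for one. The factor $\sqrt s$ produces an error $O(\eta)$. For every function $\varphi$ with $|\varphi|\le1$ we find
\begin{gather*}
\E_s\,\varphi(q_{12})\big[g_{k+1}(q_{12})-d_kq_{12}-g_k(q_{12})+2g_k(q_{13})q_{23}\big]=O(N^{-\kappa}),\\
d_{k+1}-d_k+\E_s\,g_k(q_{12})q_{12}=O(N^{-\kappa}).
\end{gather*}
Let $\tilde\chi_k$ be defined like $\chi_k$, from $\tilde\mu$. By (\ref{prod}), the pairs $(\tilde\chi_k,\tilde\chi_k(1))$ solve these equations exactly, and for $k=1$ they equal $(g_1,d_1)$. Induction on $k$ gives
\[
\int|g_k-\tilde\chi_k|\,d\tilde\mu+|d_k-\tilde\chi_k(1)|\le CN^{-\kappa}.
\]
By (\ref{holder}) and $|\tilde\chi_k-\chi_k|\le C/N$, the tildes can be removed. The density of $\mu$ is bounded below, so (\ref{holder}) turns the integral bound into a uniform bound on $[0,q_*]$, with a smaller $\kappa$. Using oddness and (\ref{holder}) once more,
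\[
|g_k(q)-\chi_k(q)|\le CN^{-\kappa}+C(|q|-q_*)_+^{1/2}\qquad(|q|\le1).
\]
Theorem \ref{T4} now follows from (\ref{sep0}) and Lemma \ref{L2}.

\section{The variational principle}

\subsection{The truncated free energy}

We first note that the minimization considered in \cite{P98} can be done for every overlap law. Put $g(r,r')=g(r',r)=r^2r'/2-r^3/6$ for $r\le r'$. For $a\le b\le c$,
\[
g(a,b)+g(a,c)+g(b,c)-abc=\tfrac16(b-a)^2(3c-b-2a)\ \ge\ \tfrac13(b-a)^3 .
\]
At fixed overlap law, Guerra's relation fixes the joint law of $(q_{12},q_{13})$, and hence the mean of each term $g$. So the cubic term $-\frac13\E q_{12}q_{23}q_{31}$ of the truncated free energy is minimal exactly on the ultrametric law.

Theorem \ref{T1} concerns a different quantity, the exact pressure of real replicas. We now prove it.

\subsection{The equations for three constrained replicas}

Fix $N$, $Q$ and a number $\varepsilon>3F-F_N(Q)\ge0$. To prove (\ref{gap}) we must show that $\Delta(Q)\le C\varepsilon^\kappa$. We may assume that $\varepsilon$ is small.

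Let $M$ be a multiple of $N$. Restrict $Z_M(Q)$ to the triples with overlap matrix $Q$ on each block of $N$ sites. By convexity of the square, the covariance of the total Hamiltonian is at most that of the sum of independent block Hamiltonians, and the variances agree. The Guerra--Toninelli interpolation \cite{GT} gives $F_M(Q)\ge F_N(Q)$. By concentration, $Z_M(Q)\ge e^{-\varepsilon M}Z^3$ at size $M$, with probability tending to one.

Now draw independent triples from the constrained Gibbs measure of size $M$. Let $\mathbf R_{ll'}$ be the $3\times3$ matrix of overlaps between triple $l$ and triple $l'$, so that $\mathbf R_{ll}=Q$. We use Panchenko's perturbation and synchronization theorems \cite{PanV}, in the following form.

\begin{quote}
One can add to the Hamiltonian an independent centered Gaussian perturbation $h$, of variance $o(M)$, such that along a subsequence $(\mathbf R_{ll'})_{l\ne l'}$ converges in law to $(\Gamma_{t_{ll'}})$. Here $t_{ll'}=\Tr\Gamma_{t_{ll'}}$ is the array of a Ruelle cascade, and $\Gamma$ is a nondecreasing Lipschitz function with symmetric positive semidefinite values.
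\end{quote}
The perturbation argument requires a constant self-overlap and Gaussian concentration of the free energy. Both hold here.

Let $\zeta$ be the law of $t_{12}$, let $t_*=\max\supp\zeta$, and put $S=\supp\zeta\cup\{0,3\}$. The Gram matrix of two triples is positive semidefinite, so $\Gamma_t\preceq Q$ on $\supp\zeta$. Set $\Gamma_0=0$ and $\Gamma_3=Q$, and interpolate linearly across the gaps of $S$. Then $\dot\Gamma_t\succeq0$ and $\Tr\dot\Gamma_t=1$ almost everywhere on $[0,3]$.

By Jensen's inequality, the constrained Gibbs average of $e^h$ is at least $e^{-\varepsilon M}$ with probability tending to one. Also $\E e^{2h}=e^{o(M)}$. Hence the law $\PP'$ of $A$ and two triples satisfies
\[
\PP'(B)\le e^{5\varepsilon M}\PP(B)+o(1),
\]
where under $\PP$ the six configurations are ordinary replicas. Put $\epsilon=C\varepsilon^\kappa$. By (\ref{transfer}), Theorem \ref{T4} and Lemma \ref{L2}, with probability tending to one each $Y_k$ among these configurations is within $\epsilon$ of $\chi_k$ of the corresponding overlap, and the entries of $\mathbf R_{12}$ have modulus at most $q_*+\epsilon$. In particular,
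\begin{equation}\label{top}
\Gamma_t^{aa}\le q_*+\epsilon\qquad(t\le t_*),
\end{equation}
where superscripts denote matrix entries.

Let $\mathbf Y^k_{ll'}$ be the matrix of the values of $Y_k$ between two triples. For continuous $\varphi$, Lemma \ref{L3} gives
\begin{gather*}
\E'\,\varphi(\Tr\mathbf R_{12})\big[\mathbf Y^{k+1}_{12}-\mathbf Y^k_{11}\mathbf R_{12}-\mathbf Y^k_{12}Q+2\mathbf Y^k_{13}\mathbf R_{32}\big]\to0,\\
\E'\big[\mathbf Y^{k+1}_{11}-\mathbf Y^k_{11}Q+\mathbf Y^k_{12}\mathbf R_{21}\big]\to0 .
\end{gather*}
Write $\chi_k[\,\cdot\,]$ for $\chi_k$ applied to each entry. Replacing $\mathbf Y^k$ by $\chi_k[\mathbf R]$ costs at most $C\epsilon\,\E'|\varphi|+o(1)$ in the first relation and $C\epsilon+o(1)$ in the second. In the limit, by (\ref{prod}) and continuity,
\[
\chi_{k+1}[\Gamma_t]=(\chi_k[\Gamma]*\Gamma)_t+O(\epsilon)\qquad(t\in S).
\]
The product (\ref{prod}) is bounded in the supremum norm on $S$. So induction gives
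\begin{equation}\label{EQ}
\Gamma^{(k)}_t=\chi_k[\Gamma_t]+O(\epsilon)\qquad(t\in S,\ k\le16).
\end{equation}

\subsection{Approximate solutions are almost ultrametric}

We show that (\ref{top}) and (\ref{EQ}) imply $\Delta(Q)\le C\epsilon^\kappa$. The argument is deterministic.

\paragraph{The gaps below $t_*$ are short.}
Let $(t,t')$ be a gap of $S$ inside $[0,t_*]$. On it, $m=\zeta([0,t])$ and $X=\dot\Gamma$ are constant. Choose $a$ with $X_{aa}\ge1/3$, and put $r=\Gamma_t^{aa}$ and $r'=\Gamma_{t'}^{aa}$.

Let $p$ be the monic polynomial of degree $8$ whose roots are $\lambda(r)$, $\lambda(r')$ and the eigenvalues of $\Lambda_t$ and $\Lambda_{t'}$. Write $\phi(z)=p(z)^2=\sum_k\phi_kz^k$. Its coefficients are bounded. By (\ref{powers}), the increment of $\sum_{k\ge1}\phi_k\Gamma^{(k)}$ over the gap is
\[
\frac{\phi(\Lambda_t)-\phi(\Lambda_{t'})}m\quad\text{if }m>0,\qquad(t'-t)\,d\phi(\Lambda_t)[X]\quad\text{if }m=0 .
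\]
Both vanish, because $p(\Lambda_t)=p(\Lambda_{t'})=0$. The entry $(a,a)$ of (\ref{EQ}) and $\lambda'=-x$ therefore give
\[
O(\epsilon)=\int_r^{r'}\phi'(\lambda(s))\,ds=\int_r^{r'}\phi(\lambda(s))\,d\Big(\frac1{x(s)}\Big).
\]
The boundary terms in this integration by parts vanish by the choice of $p$. This also holds if $r=0$, since then $\phi(\lambda(s))\le Cs^2x(s)^2$.

The measure $-d(1/x)$ is positive. By Lemma \ref{L1}, it is at least $C^{-1}x(s)\,ds$ on $(0,q_*)$. If $r<q_*$, we obtain
\[
C\epsilon\ \ge\ \int_{\lambda(r'\wedge q_*)}^{\lambda(r)}p(z)^2dz\ \ge\ \big(\lambda(r)-\lambda(r'\wedge q_*)\big)^{17}/C,
\]
because $p$ is monic of degree $8$. By (\ref{modulus}) and (\ref{top}), whether or not $r<q_*$,
\[
t'-t\le3(r'-r)\le\omega,\qquad\omega:=C\epsilon^{1/34}.
\]
We can thus choose a grid $0=t_0<\dots<t_J\le t_*$ in $S$, with steps between $\omega$ and $2\omega$, and with $t_*-t_J<\omega$.

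\paragraph{One step of the grid.}
For consecutive grid points $t<t'$, put
\[
X=\frac{\Gamma_{t'}-\Gamma_t}{t'-t},\qquad\Lambda=\Lambda_t,\qquad L_{ab}=\lambda(\Gamma_t^{ab}).
\]
Then $X\succeq0$ and $\Tr X=1$. Take increments in (\ref{EQ}) for $k=2,3$, and use (\ref{powers}) and $\epsilon/\omega\le\omega$. With $\circ$ denoting the entrywise product,
\begin{align*}
B_2&:=\Lambda X+X\Lambda=2L\circ X+O(\omega),\\
B_3&:=\Lambda^2X+\Lambda X\Lambda+X\Lambda^2=3L\circ L\circ X+O(\omega).
\end{align*}
Expanding the traces gives the identity
\[
4\Tr(XB_3)-3\Tr(B_2^2)=\|\Lambda X-X\Lambda\|_F^2 .
\]
When we substitute the entrywise expressions, the leading terms on the left cancel. So the commutator is $O(\omega^{1/2})$, and
\[
X\Lambda=L\circ X+O(\omega^{1/2}),\qquad\Lambda X\Lambda=L\circ L\circ X+O(\omega^{1/2}).
\]
Let $e_a$ be a coordinate vector and $v=(\Lambda-L_{aa})e_a$. These two relations give
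\[
|Xv|^2\le v\cdot Xv=O(\omega^{1/2}),\qquad(Xv)_b=(L_{ab}-L_{aa})X_{ab}+O(\omega^{1/2}).
\]
By (\ref{modulus}), $(\Gamma_t^{aa}-|\Gamma_t^{ab}|)^2|X_{ab}|\le C\omega^{1/4}$. The same holds with $a$ and $b$ exchanged. Hence
\begin{equation}\label{freeze}
d_{ab}(t)^2\,|X_{ab}|\le C\omega^{1/4},\qquad d_{ab}(t):=\Gamma_t^{aa}+\Gamma_t^{bb}-2|\Gamma_t^{ab}| .
\end{equation}
The function $d_{ab}(t)=\min_\pm\,(e_a\pm e_b)\cdot\Gamma_t(e_a\pm e_b)$ is nondecreasing. So (\ref{freeze}) says that once two replicas have separated, their overlap hardly changes.

\paragraph{The last gap.}
Now let $X=Q-\Gamma_{t_*}\succeq0$. On $[t_*,3]$ we have $m=1$, so the increment of $\Gamma^{(k)}$ is $X^k$. Let $\langle\cdot\rangle_{ab}$ be the uniform average over the segment between $\Gamma^{ab}_{t_*}$ and $Q_{ab}$. Equation (\ref{EQ}) gives $(X^k)_{ab}=kX_{ab}\langle\lambda^{k-1}\rangle_{ab}+O(\epsilon)$. Therefore
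\begin{align*}
\Tr X^4&=4\sum_{a,b}X_{ab}(X^3)_{ab}-3\sum_{a,b}(X^2)_{ab}^2\\
&=12\sum_{a,b}X_{ab}^2\big(\langle\lambda^2\rangle_{ab}-\langle\lambda\rangle_{ab}^2\big)+O(\epsilon)\ \le\ \sum_{a,b}X_{ab}^4+C\epsilon .
\end{align*}
Here we used that a $1$-Lipschitz function has variance at most $\ell^2/12$ on a segment of length $\ell$. On the other hand,
\[
\Tr X^4\ge\sum_a\Big(\sum_bX_{ab}^2\Big)^2\ge\sum_{a,b}X_{ab}^4+2\sum_{a\ne b}X_{aa}^2X_{ab}^2 .
\]
Since $X_{aa}^2+X_{bb}^2\ge2X_{ab}^2$, we conclude that
\begin{equation}\label{last}
|Q_{ab}-\Gamma_{t_*}^{ab}|\le C\epsilon^{1/4}\qquad(a\ne b).
\end{equation}

\paragraph{The tree.}
Put $\gamma=\omega^{1/12}$. Let $T_{ab}$ be the first grid point where $d_{ab}\ge\gamma$, or $t_J$ if there is none. Let $s_{ab}=\pm1$ be the sign of $\Gamma^{ab}_{T_{ab}}$, chosen arbitrarily if this entry is zero. Summing (\ref{freeze}) over the later steps and adding (\ref{last}),
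\[
|Q_{ab}-\Gamma_t^{ab}|\le C\gamma\qquad\text{for grid points }t\ge T_{ab}.
\]
For $t\le T_{ab}$, monotonicity gives
\[
(e_a-s_{ab}e_b)\cdot\Gamma_t(e_a-s_{ab}e_b)\le d_{ab}(T_{ab})\le C\gamma .
\]
So for such $t$, column $a$ of $\Gamma_t$ equals $s_{ab}$ times column $b$, up to $O(\gamma^{1/2})$.

Relabel the replicas so that $T_{23}\le T_{13}\le T_{12}$. Put $r=\Gamma^{11}_{T_{13}}$ and $r'=\Gamma^{11}_{T_{12}}$. Then $0\le r\le r'\le q_*+\epsilon$. Evaluating $Q_{12}$ at $T_{12}$, and the other two entries at $T_{13}$, we find
\[
(Q_{12},Q_{13},Q_{23})=(s_{12}r',\ s_{13}r,\ s_{12}s_{13}r)+O(\gamma^{1/2}).
\]
The triple on the right is within $\epsilon$ of $\cU$. Thus $\Delta(Q)\le C\gamma^{1/2}\le C\varepsilon^\kappa$, which proves (\ref{gap}).

\subsection{Completion of the proofs of Theorems 1 and 2}

By (\ref{gap}) and (\ref{rate}), $F_N(Q)-3F_N\le-\Delta(Q)^K/C$ as soon as $\Delta(Q)\ge CN^{-\kappa}$. Apply (\ref{GC}) and sum over the at most $(N+1)^3$ matrices $Q$. This proves Theorem \ref{T2}.

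For the converse in Theorem \ref{T1}, pass to a subsequence along which $Q_N$ tends to a point of $\cU$. Since $\supp\mu=[0,q_*]$, the limit theorem of \cite{AL2} shows that every ball of fixed radius $b$ around this point has probability bounded below. By (\ref{GC}), the ball contains a matrix $Q'_N$ with $F_N(Q'_N)\ge3F-o(1)$.

The three overlaps are equivalent to the numbers of sites carrying each of the four values of $(\s_i^1\s_i^2,\s_i^1\s_i^3)$. So at most $CbN$ spin flips turn a triple with matrix $Q'_N$ into one with matrix $Q_N$. This changes the energy by at most $C\sqrt b\,N\|A\|$, and each triple has at most $e^{C\sqrt bN}$ preimages. Hence $F_N(Q_N)\ge3F-C\sqrt b-o(1)$, and we let $b\to0$.

\section{Replica equivalence and the law of the overlaps}

For $n\ge1$, define the signed measure
\[
\nu_n=n\,\PP\big(|R_{1,n+1}|\in\cdot\mid\s^1,\dots,\s^n\big)-\sum_{l=2}^n\delta_{|R_{1l}|}-\mu .
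\]
Its total variation is at most $2n$. The Ghirlanda--Guerra identities with overlap law $\mu$ say that it vanishes. We shall prove that
\begin{equation}\label{GGq}
\E\int_0^1|\nu_n((t,1])|\,dt\le C_nN^{-\kappa}.
\end{equation}
Knowledge of the moments of $\nu_n$ would give only a logarithmic bound. We therefore need test functions that are singular at a chosen point $t$, and we obtain them from an extra replica at overlap $t$ from $\s^1$. We may assume that $N$ is large.

\subsection{An auxiliary replica}

Fix $t\in(0,q_*]$. Let $\mathcal B=\{\tau:|R(\s^1,\tau)-t|\le N^{-1/16}\}$ and $\Xi=\log G(\mathcal B)\le0$. By Lemma \ref{L1}, (\ref{sync}) and Chebyshev's inequality,
\[
\PP_s(\s^2\in\mathcal B)\ge N^{-1/16}/C-CN^{-1/8}.
\]
So (\ref{dom}) gives $\E e^\Xi\ge e^{-C\eta N}$, where again $\eta=N^{-1/4}$.

The conditional law of $\Xi$ given $\s^1$ does not depend on $\s^1$, and $\Xi$ is $CN$-Lipschitz in $A$. By (\ref{BE}),
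\[
e^{-C\eta N}\le\E e^{\sqrt\eta\,\Xi}\le e^{\sqrt\eta\,\E\Xi+C\eta N}.
\]
Thus $\E\Xi\ge-C\sqrt\eta N$. By (\ref{BE}) again, $\Xi\ge-C\sqrt\eta N$ except with probability $e^{-\eta N}$.

Draw $\tau$ and $\tau'$ independently from $G(\,\cdot\mid\mathcal B)$. Outside this exceptional event, the density of $\tau$ relative to an ordinary replica is at most $e^{C\sqrt\eta N}$. By (\ref{transfer}), the quantities in Theorems \ref{T2} and \ref{T4} remain $O(N^{-\kappa})$ in $L^2$ when one replica is replaced by $\tau$ or by $\tau'$. This is uniform in $t$.

Put $c_t=\chi_2(t)/t\in[0,2]$ and
\[
f_t(r)=\chi_2(r)-c_tr,\qquad\psi_t(r)=f_t(r)^2\,\mathbf 1_{\{|r|<t\}},\qquad Y=Y_2-c_tY_1 .
\]
The function $f_t$ is odd and vanishes at $t$. Both $f_t$ and $\psi_t$ are Lipschitz, uniformly in $t$.

Apply Lemma \ref{L3} to $(\s^1,\dots,\s^n,\tau)$, with $j,k\in\{1,2\}$. When tested against a function of $\s^1,\dots,\s^n$ bounded by $1$, the observable $(Y_4-2c_tY_3+c_t^2Y_2)(\s^1,\tau)$ agrees, up to $O(N^{-1/2})$, with
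\begin{multline*}
\sum_{l=1}^nY(\s^1,\s^l)Y(\s^l,\tau)-nY(\s^1,\s^{n+1})Y(\s^{n+1},\tau)\\
+Y(\s^1,\tau)Y(\tau,\tau)-Y(\s^1,\tau')Y(\tau',\tau).
\end{multline*}
We evaluate each term up to $O(N^{-\kappa})$.
\begin{itemize}
\item By separability, the observable is $(f_t*f_t)(t)$. By (\ref{prod}) and $f_t(t)=0$, this equals $-\int\psi_t\,d\mu$.
\item The term $l=1$ and the last two terms contain a factor $Y(\s^1,\tau)$ or $Y(\s^1,\tau')$. This factor is close to $f_t(t)=0$.
\item For $2\le l\le n+1$, the product $Y(\s^1,\s^l)Y(\s^l,\tau)$ is $f_t(R_{1l})f_t(R(\s^l,\tau))$. If $(t,r,r')\in\cU$, then either $|r|<t$ and $r'=r$, or $|r|\ge t$ and one of $|r|,|r'|$ equals $t$. In both cases $f_t(r)f_t(r')=\psi_t(r)$. A triple of $\cU$ whose first entry is within $\delta$ of $t$ lies within $C\delta$ of one whose first entry is $t$. So by Theorem \ref{T2} the product may be replaced by $\psi_t(R_{1l})$.
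\end{itemize}
Choosing the sign of $\int\psi_t\,d\nu_n$ as the test function gives the first of the bounds
\begin{equation}\label{test}
\E\Big|\int\psi_t\,d\nu_n\Big|\le C_nN^{-\kappa},\qquad\E\Big|\int r^2\,d\nu_n(r)\Big|\le C_nN^{-\kappa}.
\end{equation}
The second follows from Lemma \ref{L3} for $Y_2(\s^1,\s^1)$, from Theorem \ref{T4}, and from $\chi_2(1)=1-\int r^2d\mu$.

\subsection{The Ghirlanda--Guerra identities}

Let $y(r)=-\chi_2(r)/r$. Then $y'(r)=2r^{-2}\int_0^rs\,x(s)\,ds$ lies between $r/C$ and $1$. For $r>0$ we have $\psi_t(r)=r^2(y(t)-y(r))_+^2$. With $M(t)=\int_{[0,t]}r^2d\nu_n(r)$, Fubini's theorem gives
\[
\int\psi_t\,d\nu_n=2\int_0^t(y(t)-y(r))\,M(r)\,dy(r).
\]
In the variable $y(t)$, the second derivative of this function is $2M$. Its second difference with step $b$, divided by $2b^2$, is therefore an average of $M$ over a window of radius $b$. Since $M$ has total variation at most $2n$,
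\[
\int_0^{q_*}|M|\,dy\le Cnb+Cb^{-2}\int_0^{q_*}\Big|\int\psi_t\,d\nu_n\Big|\,dy(t).
\]
Take expectations, use (\ref{test}), and choose for $b$ a small negative power of $N$. Since $y'(r)\ge r/C$ and $|M|\le2n$, we get $\E\int_0^{q_*}|M(t)|\,dt\le C_nN^{-\kappa}$.

For $t>q_*$ we have $\E|M(t)|\le\E|M(1)|+2n\,\PP(|R_{12}|>t)$. By (\ref{test}) and Lemma \ref{L2}, the integral bound extends to $[0,1]$. Finally,
\[
\nu_n((t,1])=M(1)-\frac{M(t)}{t^2}+2\int_t^1\frac{M(r)}{r^3}\,dr .
\]
We use this formula for $t$ above a small negative power of $N$, and the bound $2n$ below it. This proves (\ref{GGq}).

\subsection{Many overlaps}

Ultrametricity and the Ghirlanda--Guerra identities determine the array from the law of one overlap \cite{P98,BR}. We make this reconstruction quantitative.

Fix $n$. Let $\delta=C_nN^{-\kappa}$ bound both $\E\Delta$, by Theorem \ref{T2}, and the left side of (\ref{GGq}) for $\nu_1,\dots,\nu_{n-1}$. Put $b=\delta^{1/3}$. For $U\in(0,1)$, take the thresholds $\theta_i=(i+U)b$, $i\ge0$, that lie in $[0,1]$. Round each overlap $r$ to $\operatorname{sign}(r)\,b\,\#\{i:\theta_i<|r|\}$. This moves it by at most $b$.

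Call a rounded array \emph{good} if in every triple the two smallest moduli agree and the product is nonnegative. Rounding a point of $\cU$ gives a good triple. For uniform $U$, two triples at distance $\Delta$ are rounded differently with probability at most $C\Delta/b$. Averaging over $U$, we can therefore fix it so that
\[
\PP(\text{the rounded }n\text{-array is not good})+\sum_{k<n}\sum_i\E|\nu_k((\theta_i,1])|\le C_n\delta/b .
\]

The moduli of a good array of $k$ replicas define a tree. Its vertices are a root and, for each $i$, the classes of the relation ``$a=a'$ or $|R_{aa'}|>\theta_i$''. To the class of $a$ at level $i$ we attach the event $\{|R_{a,k+1}|>\theta_i\}$, and to the root the sure event. If the array of $k+1$ replicas is good, these events do not depend on the representative $a$. The moduli in the new row are then determined by the deepest vertex whose event occurs. The indicator that a given vertex is the deepest equals the indicator of its event minus those of its children.

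In these formulas each event appears at most twice, and there are at most $C_n/b$ vertices. By exchangeability, the conditional probabilities of the events differ from their values in the cascade by errors controlled by $\nu_k$. So the total variation distance between the rounded moduli in the SK model and in the cascade increases by at most $C_n\delta/b^2$ from $k$ to $k+1$ replicas. For $n$ replicas it is at most $C_n\delta/b^2=C_nb$.

It remains to restore the signs. In a good array the nonzero entries form cliques, and all triangles in a clique have positive product. Their signs are therefore of the form $s_as_b$. The law $\PP$ is invariant under the reversal of any replica. So, given the moduli and goodness, the signs have the law produced by independent fair $s_a$. The two signed rounded arrays can thus be coupled to agree except with probability $C_nb$. Undoing the rounding costs at most $2b$, and Theorem \ref{T3} is proved.

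We have not optimized the exponents, and the argument does not determine the exact power of the cost considered in \cite{FPV}. The case of a nonzero external field is not treated here.

\end{document}
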